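\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=25mm, right=25mm, bottom=30mm]{geometry}
\usepackage{url}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\al}{\boldsymbol{\alpha}}

\title{\Large\textbf{EXPONENTIAL BLOCK SIZES IN THE\\ BLOCK SETS CONJECTURE}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The block sets conjecture of Leader, Russell and Walters is a relative of the Hales--Jewett theorem that arose in Euclidean Ramsey theory. Ivan, Leader and Walters proved that its block sizes are unbounded, by exhibiting templates of length $l$ that need blocks of size at least about $l^{1/3}$.

We show that the blocks must in fact be exponentially large, for an arithmetic reason. Suppose that a template uses at least three letters, and that $\nu$ entries remain when its commonest letter is removed. We prove that a prime divides every block size that works for all numbers of colours if and only if it is at most $\nu$. This gives a lower bound of $e^{(1-o(1))l}$, and of $e^{(2/3-o(1))l}$ over three letters. For the template with one 1, $p$ 2's and $q\geq p$ 3's, we show that a sufficiently large block size works if and only if it is divisible by every prime up to $p+1$. We also show that the block sizes are unbounded already for the templates $1223\dots3$.
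\end{abstract}

\section{Introduction}

Let us first recall where the block sets conjecture comes from and what it says.

A finite subset of a Euclidean space is \textit{Ramsey} if, for each $k$, every $k$-colouring of a Euclidean space of high enough dimension has a colour class containing a congruent copy of it. The notion is due to Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus \cite{EGMRSS}. K\v{r}\'i\v{z} \cite{K} proved that a set is Ramsey if a soluble group of isometries acts transitively on it, and Leader, Russell and Walters \cite{LRW} proposed the block sets conjecture as a combinatorial route to removing the word `soluble'. A recent preprint of OpenAI \cite{O} characterises the Ramsey sets algebraically, and shows by another route that all transitive sets are Ramsey. Our concern here is with the combinatorial statement.

For an example of a block set, take the six words $ABC1CBA$, where $(A,B,C)$ runs over the orderings of $1,2,3$. Here there are three blocks of size 2 and one fixed coordinate. In general, a \textit{template} is a non-decreasing word $T\in[m]^l$, and an \textit{arrangement} of $T$ is a word obtained by permuting its entries. Choose disjoint sets $I_1,\dots,I_l\subset[n]$ of the same size $d\geq1$, called \textit{blocks}, and fix a letter at every other coordinate. Each arrangement $x$ gives a word in $[m]^n$, by writing $x_i$ throughout $I_i$. These words form a \textit{block set}, or a \textit{copy} of $T$, with \textit{block size} $d$. We use powers for repeated letters, so that $1\,2^p3^q$ has one 1, $p$ 2's and $q$ 3's.

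\begin{conjecture}[\cite{LRW}]\label{bsc}
For every template $T$ over $[m]$ and every $k$, there are $n$ and $d$ such that every $k$-colouring of $[m]^n$ contains a monochromatic copy of $T$ with block size $d$.
\end{conjecture}

Call $d$ \textit{admissible} for $T$ if, for every $k$, this conclusion holds for some $n$ with that value of $d$. Ivan, Leader and Walters \cite{ILW} conjectured that every template has an admissible block size. Over two letters, Ramsey's theorem shows that 1 is admissible. For $123^q$, block size 2 is admissible \cite{ILW} while block size 1 is not \cite{LRW}. Soluble groups supply large admissible sizes for a few more templates, such as $1234$ and $12233333$; see \cite{K,KK,ILW2}.

In the other direction, the main theorem of \cite{ILW} is that the template $1\,2^d3^{d^3}$ needs blocks of size greater than $d$. In terms of the length $l$ this is a bound of order $l^{1/3}$, and as far as we know it has not been improved.

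Our first aim is to replace it by an exponential bound. Define the \textit{weight} $\nu$ of a template to be its length minus the multiplicity of its commonest letter. Write $\nu\#$ for the product of the primes up to $\nu$, so that $\nu\#=e^{(1+o(1))\nu}$ by the prime number theorem. For every template with at least three distinct letters, we give a finite colouring in which every monochromatic copy has block size divisible by $\nu\#$. So the template $12\dots l$ needs blocks of size $e^{(1-o(1))l}$, and $1^p2^p3^p$ needs blocks of size $e^{(2/3-o(1))l}$. A separate argument gives a lower bound of order $\sqrt l$ for every such template of weight at least 3.

Our second aim is to show that the divisibility condition is sharp. We prove that no prime greater than $\nu$ is ever forced to divide the block size. For the templates $1\,2^p3^q$ studied in \cite{ILW} we prove more: the admissible sizes are exactly the multiples of $\nu\#$, with finitely many of them left out. These statements require that admissible sizes exist at all, so on the way we give a short proof of that fact, and hence of Conjecture~\ref{bsc}. We do not determine the growth of the \textit{least} admissible size.

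The exponential bound is proved in Section 2, and the bound of order $\sqrt l$ in Section 3. Section 4 shows that no further primes are forced, and Section 5 deals with the templates $1\,2^p3^q$. Section 6 contains some open problems.

\section{Exponential block sizes}

An \textit{occurrence} of a word $y$ in a word $w$ is a set of coordinates, not necessarily consecutive, on which $w$ reads $y$. For a prime $\pi$, our colouring will count occurrences of words of length $\pi$, modulo $\pi$. This develops the idea in \cite{ILW} of recording how often one letter precedes another. Divisibility by small primes is also the source of the exponential lower bounds for min-wise independent permutations \cite{BCFM} and permutation-fair dice \cite{GHR}. In those problems the relevant counts are equal by definition. Here they are mixed up with contributions from the fixed coordinates, over which we have no control.

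\begin{theorem}\label{main}
Let $T$ be a template over $[m]$ with at least three distinct letters and with weight $\nu$. Colour each finite word on $[m]$ by recording, for every prime $\pi\leq\nu$ and every $y\in[m]^\pi$, the number of occurrences of $y$ modulo $\pi$. Then every monochromatic copy of $T$ has block size divisible by $\nu\#$.
\end{theorem}

We start with a special case, which already gives an exponential bound. The double count is modelled on a well-known proof of the Erd\H{o}s--Ginzburg--Ziv theorem (see \cite{AD}).

\begin{lemma}\label{count}
Let $\pi$ be prime. If the number of occurrences of $2^{\pi-1}1$ is constant modulo $\pi$ on a copy of $1\,2^{\pi-1}3^{\pi-1}$ with block size $d$, then $\pi$ divides $d$.
\end{lemma}

\begin{proof}
We add up the numbers of occurrences over all arrangements. There are $(2\pi-1)!/((\pi-1)!)^2$ arrangements, which is a multiple of $\pi$, so the total is $0$ modulo $\pi$.

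Now fix $\pi$ coordinates, and suppose that they meet exactly $j$ blocks. If some arrangement puts $2^{\pi-1}1$ on these coordinates, then the number of arrangements that do so is a multinomial coefficient, with upper entry $2\pi-1-j$ and all lower entries less than $\pi$. For $j<\pi$ this is a multiple of $\pi$. For $j=\pi$ there is exactly one such arrangement. Hence the total is congruent to $\binom{2\pi-1}{\pi}d^\pi$, which is $d$ modulo $\pi$.
\end{proof}

This argument needs $2\pi-1$ blocks, and in general we may have as few as $\pi+1$. The idea for the general case is to encode the counts as polynomials in the contents of the blocks, and to extrapolate to the situation in which every block holds the commonest letter. The error in this extrapolation will turn out to be $-d$. On the other hand, it splits into one contribution from each of the other letters. The next lemma will show that these contributions are proportional to the multiplicities of the letters, which we can arrange to add up to $\pi$.

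\begin{lemma}\label{ratio}
Let $1\leq r\leq s$, and let $\pi>s+1$ be prime. Let $P_1,\dots,P_{s+1},R_\alpha,R_\beta$ be homogeneous polynomials of degree $r+s-1$ in $\mathbb F_\pi[\alpha,\beta,z_1,\dots,z_{s+1}]$, such that each permutation of the $z_i$ permutes the $P_i$ in the same way. For $z\in\{0,\alpha,\beta\}^{s+1}$ and $\delta\in\{\alpha,\beta\}$, put
\[F_\delta(z)=R_\delta(z)+\sum_{i:\,z_i=\delta}P_i(z)\in\mathbb F_\pi[\alpha,\beta].\]
Suppose that $F_\alpha(z)=F_\beta(z)=0$ for every $z$ with at most $r$ entries equal to $\beta$, except perhaps for $\zero=(0,\dots,0)$ and $\al=(\alpha,\dots,\alpha)$. Then
\begin{equation}\label{corner}
\alpha F_\alpha(\zero)=v\alpha^s\beta^r\quad\text{and}\quad\beta F_\beta(\zero)=u\alpha^s\beta^r
\end{equation}
for some $u,v\in\mathbb F_\pi$ with $su=rv$.
\end{lemma}

\begin{proof}
A \textit{face} of dimension $j$ with values $\gamma,\gamma'$ is obtained by letting $j$ coordinates range over $\{\gamma,\gamma'\}$ and fixing the rest. The alternating sum of a polynomial in $\alpha,\beta,z$ over such a face is divisible by $(\gamma-\gamma')^j$. On the face, the indicator of $z_i=\delta$ is constant if $\delta\notin\{\gamma,\gamma'\}$, and in any case becomes a polynomial when multiplied by $\gamma-\gamma'$. So $(\gamma-\gamma')F_\delta$ agrees with a polynomial on the face, as does $F_\delta$ itself if $\delta\notin\{\gamma,\gamma'\}$. The function
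\[E=\alpha F_\alpha+\beta F_\beta=\alpha R_\alpha+\beta R_\beta+\sum_i z_iP_i\]
is a polynomial everywhere.

Through $\zero$ there is a face of dimension $s$ with values $0,\alpha$, and one of dimension $r$ with values $0,\beta$. On each of them, $\alpha F_\alpha$ and $\beta F_\beta$ are polynomials that vanish away from $\zero$. So their values at $\zero$ are divisible by $\alpha^s\beta^r$. These values are homogeneous of degree $r+s$, which gives \eqref{corner} for some $u$ and $v$.

In the same way, using faces through $\al$ with values $0,\alpha$ and $\alpha,\beta$, we see that $E(\al)$ and $(\beta-\alpha)F_\beta(\al)$ are scalar multiples of $\alpha^s(\beta-\alpha)^r$. The face $\{0,\alpha\}^{s+1}$ shows that $f(\al)\equiv(-1)^sf(\zero)$ modulo $\alpha^{s+1}$, both for $f=E$ and for $f=F_\beta$. This determines the scalars:
\[E(\al)=(u+v)(-\alpha)^s(\beta-\alpha)^r,\qquad F_\beta(\al)=u(-\alpha)^s(\beta-\alpha)^{r-1}.\]
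Since $\alpha F_\alpha=E-\beta F_\beta$, it follows that
\begin{equation}\label{other}
F_\alpha(\al)\equiv(-1)^s\big(v\alpha^{s-1}\beta^r-(rv+u)\alpha^s\beta^{r-1}\big)\pmod{\alpha^{s+1}}.
\end{equation}

Now let $Q$ be obtained from $P_{s+1}$ by setting $\alpha=z_{s+1}=0$. It is symmetric in $z_1,\dots,z_s$. For $i+j\leq s$, let $Q_{i,j}\in\mathbb F_\pi[\beta]$ be the coefficient of $z_1\cdots z_j$ in $Q$, after $i$ of the remaining variables have been set to $\beta$ and the rest to 0. Consider a face of dimension $j+1$ with values $0,\alpha$, in which $i$ of the fixed coordinates are $\beta$ and the rest are 0. Take the alternating sum of $F_\alpha$ over it, with positive sign at the point with the most $\alpha$'s. Modulo $\alpha^{j+1}$, the polynomial $R_\alpha$ contributes nothing, and the summand belonging to each of the $j+1$ moving coordinates contributes $Q_{i,j}\alpha^j$. So the sum is $(j+1)Q_{i,j}\alpha^j$ modulo $\alpha^{j+1}$.

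If $1\leq i\leq r$ then $F_\alpha$ vanishes on the face, and so $Q_{i,j}=0$. If $i=0$ then the sum is $(-1)^{j+1}F_\alpha(\zero)$, with an extra term $F_\alpha(\al)$ when $j=s$. By \eqref{corner} and \eqref{other}, we get $Q_{0,j}=0$ for $j\leq s-2$, and
\begin{equation}\label{top}
sQ_{0,s-1}=(-1)^sv\beta^r,\qquad (s+1)Q_{0,s}=(-1)^{s+1}(rv+u)\beta^{r-1}.
\end{equation}

Finally, apply to $Q$ the operation $f\mapsto\beta f'(0)+f(0)-f(\beta)$ in each of $z_1,\dots,z_r$, and the operation $f\mapsto f'(0)$ in each of $z_{r+1},\dots,z_s$. This kills every monomial of degree less than $2r+(s-r)$, so it kills $Q$. Expanding in terms of the $Q_{i,j}$, we obtain
\[\beta^rQ_{0,s}+r\beta^{r-1}Q_{0,s-1}=0.\]
By \eqref{top} this says that $s(rv+u)=r(s+1)v$, that is, $su=rv$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a monochromatic copy of $T$ with block size $d$, and a prime $\pi\leq\nu$. We may delete entries from $T$, by fixing the letters in some of the blocks. So, renaming the letters, we may assume that $T$ has letters $0,1,\dots,t$, where $t\geq2$, with positive multiplicities $\mu_0,\dots,\mu_t$ satisfying
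\[\mu_1+\dots+\mu_t=\pi,\qquad \mu_0=\mu_1=s,\qquad \mu_a\leq s\text{ for all }a.\]
Thus $l=s+\pi$ and $s\leq\pi-1$. If $s=\pi-1$ then we are done by Lemma \ref{count}, so assume that $s+1<\pi$.

We first encode the colouring. We work over $\mathbb F_\pi$, with indeterminates $h_1,\dots,h_t$ and $z_1,\dots,z_l$, and we put $h_a=0$ for $a=0$ and for every letter $a$ not in $T$. Let $e_{\pi-1}$ denote the elementary symmetric polynomial of degree $\pi-1$. For $1\leq b\leq t$, the polynomial
\[C_b=\sum_{j:\,w_j=b}e_{\pi-1}(h_{w_1},\dots,h_{w_{j-1}})\]
is determined by the colour of $w$, so it is the same for all words $w$ in our copy.

Label each coordinate of the block $I_i$ with $z_i$, and each fixed coordinate holding a letter $a$ with $h_a$. Let the \textit{contribution} of a coordinate be $e_{\pi-1}$ of the labels before it. Let $P_i$ be the total contribution of $I_i$, and let $R_b$ be the total contribution of the fixed coordinates holding $b$, minus $C_b$. These polynomials are homogeneous of degree $\pi-1$, and for every arrangement $x$ we have
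\begin{equation}\label{vanish}
R_b+\sum_{i:\,x_i=b}P_i=0\quad\text{when }z=(h_{x_1},\dots,h_{x_l}).
\end{equation}
Let $o$ be the point given by $h_1=\dots=h_t=1$ and $z=0$. If $N$ fixed coordinates hold one of the letters $1,\dots,t$, then Lucas's theorem gives
\begin{equation}\label{defect}
\sum_{b=1}^tR_b(o)=\binom N\pi-\binom{N+\pi d}{\pi}=-d.
\end{equation}

Next we eliminate $\pi-1$ of the blocks. Split $[l]$ into a set $K$ of size $s+1$ and a set $L$ of size $\pi-1$. Both \eqref{vanish} and \eqref{defect} survive any relabelling of the blocks. The group $\mathrm{Sym}(K)\times\mathrm{Sym}(L)$ has order prime to $\pi$, so we may average over it. We may therefore assume that this group, acting on the $z_i$, fixes each $R_b$ and permutes the $P_i$ as it permutes their indices. In particular, we can write $P_j=\sum_{c}z_j^c\psi_c$ for all $j\in L$, where the $\psi_c$ are homogeneous, invariant, and independent of $j$.

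A polynomial $f$ that is symmetric in the $z_j$ with $j\in L$ can be written uniquely in terms of the other variables and the power sums $\sum_{j\in L}z_j^c$, for $1\leq c<\pi$. Let $f^*$ be the result of replacing these power sums by
\[\sum_{a=1}^t\mu_ah_a^c-\sum_{i\in K}z_i^c.\]
Then $f^*$ agrees with $f$ on every arrangement. Also $f^*(o)=f(o)$, because $\mu_1+\dots+\mu_t=\pi$. For $1\leq b\leq t$ and $i\in K$, put
\[\widetilde R_b=R_b^*+\mu_b\sum_ch_b^c\psi_c^*,\qquad \widetilde P_i=P_i^*-\sum_cz_i^c\psi_c^*.\]
For $x\in\{0,\dots,t\}^K$, let $F_b(x)$ be the value of $\widetilde R_b+\sum_{i\in K:\,x_i=b}\widetilde P_i$ when each $z_i$ is set to $h_{x_i}$. If $x$ uses each letter $a$ at most $\mu_a$ times, then it extends to an arrangement. In that case $F_b(x)$ is the left-hand side of \eqref{vanish}, since $b$ occurs $\mu_b$ times in all, and so $F_b(x)=0$. Moreover, \eqref{defect} remains true with $\widetilde R_b$ in place of $R_b$.

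For each $a\geq1$, consider a face through $\zero$ of dimension $\mu_a$, with values $0,a$. As in the proof of \eqref{corner}, it shows that $h_a^{\mu_a}$ divides $h_bF_b(\zero)$. Comparing degrees, we find scalars $c_b$ with
\[h_bF_b(\zero)=c_b\,h_1^{\mu_1}\cdots h_t^{\mu_t}.\]
Evaluating at $o$ gives $c_1+\dots+c_t=-d$.

Now fix $b\geq2$, and take the coefficient of $\prod_{a\neq0,1,b}h_a^{\mu_a}$ in $\widetilde R_1$, in $\widetilde R_b$ and in each $\widetilde P_i$. These coefficients are polynomials in $h_1$, $h_b$ and the $z_i$, and they satisfy the hypotheses of Lemma \ref{ratio} with $\alpha=h_1$, $\beta=h_b$ and $r=\mu_b$. Hence $sc_b=\mu_bc_1$. This also holds for $b=1$, and summing over $b$ gives $-sd=\pi c_1=0$ in $\mathbb F_\pi$. So $\pi$ divides $d$.
\end{proof}

For the template $1\,2^p3^q$ with $p\leq q$, only Lemma \ref{count} is needed, and so $(p+1)\#$ colours are enough. Thus a template of length $(2+o(1))\log d$ from this family already rules out all block sizes up to $d$. We also note that allowing blocks of unequal sizes does not avoid the bound. Indeed, if the colour also records the number of appearances of one letter of $T$ modulo $\nu\#$, then blocks of size less than $\nu\#$ must all have the same size.

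\section{The template $1223\dots3$}

Up to renaming, the only templates with at least three letters and weight 2 are the templates $123^q$. So by Theorem \ref{main} every other template with at least three letters needs a block size divisible by 6, and the result of \cite{ILW} that block size 2 suffices extends to no further such template.

One might still expect the block size to be bounded in terms of the weight. In this section we show that this fails as soon as the weight is 3. The obstruction is now linear-algebraic: the second moments of the positions of the blocks must look the same from inside any two blocks, and small blocks have too few points for this.

\begin{theorem}\label{root}
Let $T$ be the template $1223\dots3$ of length $l\geq55d^2$. Colour each word by the number of occurrences of $221$ modulo $2d^3+1$. Then no monochromatic copy of $T$ has block size at most $d$.
\end{theorem}

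\begin{proof}
Suppose that there is such a copy, with blocks $I_1,\dots,I_l$ listed in order of their first elements. For a coordinate $u$, let $n_a(u)$ be the number of elements of $I_a$ before $u$. For $j<l$, define a symmetric bilinear form on real functions of the coordinates by
\[B_j(f,g)=\sum_{u\in I_j}f(u)g(u)-\sum_{u\in I_l}f(u)g(u).\]
It has rank at most $2d$.

Let $a,a',b,b',j,l$ be distinct. Consider the eight arrangements with one 2 at $a$ or $a'$, the other 2 at $b$ or $b'$, and the 1 at $j$ or $l$, and take the alternating sum of their numbers of occurrences of $221$. Occurrences that do not meet all three chosen blocks cancel. What remains is $B_j(n_a-n_{a'},n_b-n_{b'})$. This is a multiple of $2d^3+1$ of absolute value at most $2d^3$, so it is zero.

Choose a maximal family of disjoint pairs $\{a,a'\}$ in $[l]\setminus\{j,l\}$ with $B_j(n_a-n_{a'},n_a-n_{a'})\neq0$, and let $E_j$ be their union. The corresponding differences are pairwise orthogonal for $B_j$, so there are at most $2d$ pairs, and $|E_j|\leq4d$. Suppose that $f=\sum\lambda_an_a$, where $\sum\lambda_a=0$ and the indices $a$ avoid $E_j\cup\{j,l\}$. By maximality,
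\[B_j(f,f)=-\tfrac12\sum_{a,a'}\lambda_a\lambda_{a'}B_j(n_a-n_{a'},n_a-n_{a'})=0.\]
Hence any such $f$ that vanishes on $I_l$ also vanishes on $I_j$.

Call the first $2d+4$ positive multiples of $8d+1$ the \textit{markers}. They are all less than $l$, and each is preceded by a gap of $8d$ other indices. The sets $E_j$ belonging to the markers cover at most $8d(d+2)$ indices, so at least $d+2$ gaps contain an uncovered index. Choose one from each of $d+2$ gaps. Since we are imposing at most $d+1$ linear conditions, there is a non-zero vector $\lambda$ on the chosen indices such that $\sum\lambda_a=0$ and $f=\sum\lambda_an_a$ vanishes on $I_l$. Then $f$ vanishes on $I_j$ for every marker $j$.

Let $a$ be least with $\lambda_a\neq0$, let $j$ be the next marker, and let $u$ be the first element of $I_j$. Then $n_a(u)>0$, while $n_b(u)=0$ for all $b>j$. So $f(u)\neq0$, a contradiction.
\end{proof}

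An admissible size stays admissible if we delete entries from the template or identify letters. Let $T$ have length $l$, at least three letters, and weight at least 3. If its second commonest letter is repeated, keep two copies of it and one copy of the third commonest letter, and identify all the other letters. If not, choose three letters other than the commonest, identify two of them, and identify all the unchosen letters. In either case we reach $1223\dots3$ with length at least $l/3$. So every admissible size for $T$ is greater than $\sqrt{l/165}$.

\section{No other primes are forced}

We now turn to positive results. The admissible sizes are closed under addition, by the usual product argument: if $n_1$ works for size $d_1$ and $k$ colours, and $n_2$ works for size $d_2$ and $k^{m^{n_1}}$ colours, then $n_1+n_2$ works for size $d_1+d_2$ and $k$ colours. So if admissible sizes exist, and $g(T)$ is their greatest common divisor, then every sufficiently large multiple of $g(T)$ is admissible.

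\begin{theorem}\label{primes}
Let $T$ be a template with at least three distinct letters and with weight $\nu$. Then $T$ has admissible block sizes, and the primes dividing $g(T)$ are exactly the primes up to $\nu$.
\end{theorem}

We shall obtain block sets from identities in a free group. A \textit{term} over a group $G$ is a formal product of constants from $G$ and symbols $x_1^{\pm1},\dots,x_l^{\pm1}$. It is \textit{positive} if no $x_i^{-1}$ appears, and it has \textit{degree} $d$ if every $x_i$ has exponent sum $d$. Given $T$, we identify one commonest letter with the identity $e$ of the free group $F$ on the other letters. The arrangements of $T$ then form a set $X\subset F^l$.

The use of ultrafilters to turn free group identities into monochromatic words is taken from \cite{O}.

\begin{lemma}\label{transfer}
If a positive term over $F$ of degree $d\geq1$ is constant on $X$, then $d$ is admissible for $T$.
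\end{lemma}

\begin{proof}
Let $W$ be the semigroup of non-empty words on $[m]$. It is enough to find a monochromatic copy with block size $d$ in every finite colouring of $W$, since bad $k$-colourings of all the sets $[m]^n$ would combine into a bad $k$-colouring of $W$.

The ultrafilters on $W$ form a semigroup $\beta W$ containing $W$. A set $C$ belongs to a product $qq'$ if and only if, for $q$-almost all $v$, for $q'$-almost all $v'$, we have $vv'\in C$. There is an idempotent $\omega\in\beta W$ such that $H=\omega(\beta W)\omega$ is a group with identity $\omega$; any minimal idempotent will do (see \cite{HS}).

Let $b$ be the letter identified with $e$. There is a homomorphism $\theta:F\to H$ with $\theta(a)=(\omega a\omega)(\omega b\omega)^{-1}$ for every letter $a$, including $b$. Write the term as $c_0x_{i_1}c_1\cdots x_{i_L}c_L$, and put $q_0=\theta(c_0)$ and $q_j=(\omega b\omega)^{-1}\theta(c_j)$ for $j\geq1$. Applying $\theta$, we see that the ultrafilter $q_0x_{i_1}q_1\cdots x_{i_L}q_L$ is the same for all arrangements $x$, where the $x_i$ are now read as letters in $W$.

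This ultrafilter contains a colour class $C$. As there are only finitely many arrangements, we can choose words $v_0,\dots,v_L$ in turn so that $v_0x_{i_1}v_1\cdots x_{i_L}v_L\in C$ for all $x$. This is the required copy of $T$.
\end{proof}

The next lemma supplies such terms. Its outline, which is to treat one orbit at a time and to merge two values at a time, follows K\v{r}\'i\v{z} \cite{K} and Kanellopoulos and Karamanlis \cite{KK}. In place of solubility, we use the fact that a symmetric function of all but one of the variables is, on a single orbit, a function of the missing variable.

\begin{lemma}\label{symmetric}
Let $A$ be a finite subset of a group $G$, and let $l\geq1$. Then there is a positive term over $G$ that defines a symmetric function on $A^l$, and whose degree is a positive integer with no prime factor greater than $l$.
\end{lemma}

\begin{proof}
Suppose that $S_l$ acts on a finite set $Y$, and let $f:Y\to G$. Say that a function is \textit{derived} from $f$ if it is a product of constants and $L$ translates $y\mapsto f(\sigma y)$, where $L\geq1$ has no prime factor greater than $l$. This relation is transitive. We claim that, for every $G$, $Y$ and $f$, some function derived from $f$ is $S_l$-invariant.

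The claim for $l$ implies the lemma for $l$. Indeed, we may assume that $G$ is free on $A$ and that $|A|\geq2$, since we can apply a homomorphism afterwards. Taking $Y=A^l$ and $f(x)=x_1$, we get a positive term that is symmetric on $A^l$. Comparing exponent sums at the permutations of $(a,b,\dots,b)$, where $a\neq b$, shows that each variable occurs $L/l$ times.

We prove the claim by induction on $l$, the case $l=1$ being trivial. If a function is constant on an orbit, then so is everything derived from it. So we may treat the orbits one after another. Each orbit is an image of $S_l$, so we may assume that $Y=S_l$, with the action by left multiplication.

By the claim for $l-1$, some function derived from $f$ has the form $\tau\mapsto\phi(\tau^{-1}(l))$, where $\phi:[l]\to G$. Choose such a $\phi$ with as few values as possible. Its translates are the functions $\tau\mapsto\phi(\tau^{-1}(i))$. Suppose for a contradiction that $\phi$ takes two distinct values $a=\phi(j)$ and $b=\phi(j')$.

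The lemma for $l-1$ gives a positive term $S$, of degree $D$ say, that is symmetric on $\phi([l])^{l-1}$. Let $\psi(i)$ be the value of $S$ at the $l-1$ elements $\phi(i')$ with $i'\neq i$. Note that $\psi(i)$ depends only on $\phi(i)$. If we substitute the elements $\phi(i)$ with $i\neq j,j'$ for all but one of the variables of $S$, we are left with a term $c_0yc_1\cdots yc_D$. This equals $\psi(j)$ when $y=b$, and $\psi(j')$ when $y=a$. Now put
\[\chi=a^{-1}\phi\, b^{-1},\qquad \phi'=\psi\,c_D^{-1}\chi\,c_{D-1}^{-1}\cdots\chi\,c_0^{-1}.\]
Since $\chi(j)=b^{-1}$ and $\chi(j')=a^{-1}$, we have $\phi'(j)=\phi'(j')=e$. Also $\phi'(i)$ depends only on $\phi(i)$, so $\phi'$ takes fewer values than $\phi$. But $\phi'(\tau^{-1}(l))$ is a product of constants and $(l-1)D+D=lD$ translates of $\phi(\tau^{-1}(l))$, so it is derived from $f$. This contradicts the choice of $\phi$.
\end{proof}

By Lemmas \ref{transfer} and \ref{symmetric}, every template has an admissible size, and so $g(T)$ is defined. When we come to compute it, we can forget about positivity.

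\begin{lemma}\label{inverses}
If any term over $F$ of degree $d\geq1$ is constant on $X$, then $g(T)$ divides $d$.
\end{lemma}

\begin{proof}
By Lemma \ref{symmetric} there is a positive term $V$, of some degree $D\geq1$, that is constant on $X$. Multiplying by a constant, we may assume that $V=e$ on $X$. If we write $V=V'x_iV''$, then $x_i^{-1}=V''V'$ on $X$. Replacing one occurrence of $x_i^{-1}$ by $V''V'$ increases every exponent sum by $D$. Doing this throughout the given term, we get a positive term of degree $d+ND$, for some $N\geq0$, that is constant on $X$. By Lemma \ref{transfer}, both $D$ and $d+ND$ are admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primes}]
Every prime up to $\nu$ divides $g(T)$, by Theorem \ref{main}. For the converse, let $A\subset F$ be the set of letters. By Lemma \ref{symmetric}, there is a term $S$ that is symmetric on $A^\nu$ and whose degree $D$ has no prime factor greater than $\nu$. We may assume that $S(e,\dots,e)=e$.

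If $x\in A^l$ has at most $\nu$ entries other than $e$, let $S[x]$ be the value of $S$ at those entries, padded with $e$'s. For $I\subset[l]$, let $x^I$ be obtained from $x$ by replacing the entries outside $I$ by $e$. For fixed $I$ with $|I|\leq\nu$, the function $S[x^I]$ is given by a term in which each $x_i$ with $i\in I$ has exponent sum $D$. Define $W_0=e$ and
\[W_r(x)=W_{r-1}(x)\prod_{|I|=r}W_{r-1}(x^I)^{-1}S[x^I]\qquad(1\leq r\leq\nu),\]
with the product taken in any order. By induction, $W_r(x)=S[x]$ whenever $x$ has at most $r$ entries other than $e$, because the factor indexed by $I$ is trivial unless $I$ is exactly the set of positions of those entries. So $W_\nu$ is constant on $X$. Now $W_1$ has degree $D$, and all the factors added later have degree 0. Hence $g(T)$ divides $D$, by Lemma \ref{inverses}.
\end{proof}

\section{The template $12\dots23\dots3$}

Theorem \ref{primes} does not say to what power each prime divides $g(T)$. For the templates of \cite{ILW}, we can show that it is always the first power. By symmetry, we may assume that there are at least as many 3's as 2's.

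\begin{theorem}\label{exact}
Let $T=1\,2^p3^q$, where $1\leq p\leq q$. Then $g(T)=(p+1)\#$. Thus a sufficiently large block size is admissible for $T$ if and only if it is divisible by every prime up to $p+1$.
\end{theorem}

The reason is that commutators have degree 0, and that they let us make corrections which affect only the arrangements with the 1 in a given position. This reduces the problem to a calculation in an abelian group. We write $[g,h]=ghg^{-1}h^{-1}$.

\begin{proof}
Let the letters $1,2,3$ correspond to $a,t,e$ respectively, so that $F$ is free on $a$ and $t$. Let $G$ be the group of functions $X\to F$ that are given by terms, and let $K$ consist of those given by terms of degree 0. Then $K$ is a normal subgroup of $G$ containing all constants and all commutators. Put $\rho=x_1\cdots x_lt^{-p}$ and $P=(p+1)\#$. It is enough to show that $\rho^P\in K$. Indeed, this gives a term of degree $P$ that is constant on $X$, and we then apply Lemma \ref{inverses} and Theorem \ref{main}.

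Let $X_i=\{x\in X:x_i=a\}$, and let $\epsilon_j:X\to\{0,1\}$ be the indicator of $x_j=t$. If $f$ is an integer combination of $1,\epsilon_1,\dots,\epsilon_l$, let $a_{i,f}$ be the function that equals $t^fat^{-f}$ on $X_i$ and $e$ elsewhere. Let $N$ be the group generated by all the $a_{i,f}$; we do not claim that it lies in $G$. We first show that
\begin{equation}\label{abelian}
[N,N]\subset K\quad\text{and}\quad a_{i,f+1}\,a_{i,f}^{-1}\in K.
\end{equation}

Let $G_i$ be the group of restrictions to $X_i$ of the members of $G$. It is generated by $a$, $t$ and the $t^{\epsilon_j}$. Those of its members whose extension by $e$ lies in $K$ form a normal subgroup $K_i$. For every $g\in G$, the commutator $[x_i,\,gx_it^{-1}g^{-1}]$ lies in $K$, and it is trivial outside $X_i$, where $x_i$ is $e$ or $t$. So in $G_i/K_i$ the element $a$ commutes with every conjugate of $at^{-1}$. In particular it commutes with $t$, and so $t$ is central. It follows that $a$ commutes with all of its own conjugates. As the $X_i$ are disjoint, this proves \eqref{abelian}.

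Thus $M=N/(N\cap K)$ is an abelian group, which we write additively. Let $y_1,\dots,y_l$ be indeterminates, and put $z_j=y_j-1$. For a set $S$, write $y_S$ and $z_S$ for the products over $j\in S$. Let $\lambda_i:\mathbb Z[y_j:j\neq i]\to M$ be the additive map that sends $\prod y_j^{c_j}$ to the class of $a_{i,f}$, where $f=\sum c_j\epsilon_j$.

Let $i$ and $j$ be distinct indices outside $S$, and put $g=\prod_{u\in S}x_u$ and $f=\sum_{u\in S}\epsilon_u$. Then
\[g[x_i,x_j]g^{-1}=a_{i,f}\,a_{i,f+\epsilon_j}^{-1}\,a_{j,f+\epsilon_i}\,a_{j,f}^{-1}.\]
This lies in $K$, so $\lambda_i(y_Sz_j)=\lambda_j(y_Sz_i)$. By linearity, the same holds with $z_S$ in place of $y_S$. Hence, for non-empty $U\subset[l]$, the element $\langle U\rangle=\lambda_i(z_{U\setminus\{i\}})$ does not depend on the choice of $i\in U$. Put $E_r=\sum_{|U|=r}\langle U\rangle$. Since $\rho=\prod_ia_{i,\epsilon_1+\dots+\epsilon_{i-1}}$, it lies in $N$, and its class is
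\[\sum_i\lambda_i\Big(\prod_{j<i}(1+z_j)\Big)=E_1+\dots+E_l.\]
It remains to show that $PE_r=0$ for each $r$. For $r=1$ this is clear, as $E_1$ is the class of the constant function $a$, which lies in $K$.

Fix $r\geq2$, and let $\gamma=[t,[t,\dots,[t,a]\dots]]$, with $r-1$ copies of $t$. For $i\notin S$ and $|S|\leq r-1$, let $\Gamma_{i,S}$ be the function that equals $\gamma$ at those $x\in X_i$ with $x_j=t$ for all $j\in S$, and equals $e$ elsewhere. It is obtained from $a_{i,0}$ by taking $r-1$ successive commutators, one with $t^{\epsilon_j}$ for each $j\in S$ and the rest with $t$. Expanding these, and using \eqref{abelian}, we see that $\Gamma_{i,S}\in N$, and that its class is $\lambda_i(z_S)=\langle S\cup\{i\}\rangle$ if $|S|=r-1$, and is 0 if $|S|<r-1$.

If $r>p+1$, then $\Gamma_{i,S}$ is trivial whenever $|S|=r-1$, and so $E_r=0$. Suppose then that $r\leq p+1$. Let $V\subset[l]$ have size $s$, where $0<s<r$, and let $i\in V$. Every arrangement has exactly $p$ entries equal to $t$, so
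\[\prod_{U\supset V,\ |U|=r}\Gamma_{i,U\setminus\{i\}}=\big(\Gamma_{i,V\setminus\{i\}}\big)^{\binom{p+1-s}{r-s}}.\]
The right-hand side has class 0, so the sum of $\langle U\rangle$ over these $U$ is 0. Summing over $V$ gives
\[\binom rsE_r=0\qquad\text{for all }0<s<r.\]
The greatest common divisor of these binomial coefficients divides $r$. It is also squarefree: if $\pi^c$ is the exact power of a prime factor $\pi$ in $r$, then Kummer's theorem shows that $\pi$ divides $\binom{r}{\pi^{c-1}}$ exactly once. So it divides $P$, and $PE_r=0$, as required.
\end{proof}

By Theorem \ref{root}, the words `sufficiently large' cannot be removed. For $p=2$ we have $g(T)=6$ for every $q\geq2$, and yet the least admissible size tends to infinity with $q$.

\section{Discussion and open problems}

The main quantity that we have not determined is the least admissible block size $d(T)$. For templates with at least three letters and weight at least 3, Sections 2 and 3 together give
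\[\log d(T)\geq c(\nu+\log l)\]
for an absolute constant $c>0$. The recursion in Lemma \ref{symmetric} gives an upper bound that is far larger than this.

\begin{question}
Is there an absolute constant $C$ such that $\log d(T)\leq C(\nu+\log l)$ for every template $T$ of length $l$ and weight $\nu$?
\end{question}

We cannot answer this even for $1\,2^p3^p$. It is true for $1223\dots3$. In the notation of Section 5, the positive term
\[x_1\cdots x_l\,(at^2)^{-1}\,x_l\cdots x_1\,(t^2a)^{-1}\]
takes one fixed value if the 1 lies between the two 2's, and the value $e$ otherwise. The 3-transitive action of $PGL_2$ on a projective line of suitable size gives $O(l^3)$ orderings of $[l]$ in which each triple appears equally often in each order. The product of the corresponding reordered terms is constant on $X$, and so $d(T)=O(l^3)$ by Lemma \ref{transfer}. It would be interesting to know the right exponent here.

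Finally, we know the prime factors of $g(T)$ for every template, but among templates with at least three letters we have found their multiplicities only for $1\,2^p3^q$. The proof of Theorem~\ref{exact} depends on the fact that, once the position of the 1 is known, the remaining entries commute.

\begin{question}
What is $g(T)$ for a general template with at least three letters? In particular, is it always $e^{(1+o(1))\nu}$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AD} N.~Alon and M.~Dubiner, \textit{Zero-sum sets of prescribed size}, in Combinatorics, Paul Erd\H{o}s is Eighty, Vol.~1, J\'anos Bolyai Math. Soc., 1993, 33--50.

\bibitem{BCFM} A.~Z.~Broder, M.~Charikar, A.~M.~Frieze and M.~Mitzenmacher, \textit{Min-wise independent permutations}, J. Comput. System Sci. \textbf{60} (2000), 630--659.

\bibitem{EGMRSS} P.~Erd\H{o}s, R.~L.~Graham, P.~Montgomery, B.~L.~Rothschild, J.~Spencer and E.~G.~Straus, \textit{Euclidean Ramsey theorems I}, J. Combin. Theory Ser. A \textbf{14} (1973), 341--363.

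\bibitem{GHR} T.~Gaven\v{c}iak, B.~Haeupler and V.~Rozho\v{n}, \textit{General constructions of permutation-fair dice}, arXiv:2610.15421.

\bibitem{HS} N.~Hindman and D.~Strauss, \textit{Algebra in the Stone--\v{C}ech Compactification}, 2nd ed., de Gruyter, 2012.

\bibitem{ILW} M.-R.~Ivan, I.~Leader and M.~Walters, \textit{Block sizes in the block sets conjecture}, arXiv:2406.01459.

\bibitem{ILW2} M.-R.~Ivan, I.~Leader and M.~Walters, \textit{Generalised prisms and Euclidean Ramsey theory}, arXiv:2606.13472.

\bibitem{KK} V.~Kanellopoulos and M.~Karamanlis, \textit{A Hales--Jewett type property of finite solvable groups}, arXiv:1905.04892.

\bibitem{K} I.~K\v{r}\'i\v{z}, \textit{Permutation groups in Euclidean Ramsey theory}, Proc. Amer. Math. Soc. \textbf{112} (1991), 899--907.

\bibitem{LRW} I.~Leader, P.~A.~Russell and M.~Walters, \textit{Transitive sets in Euclidean Ramsey theory}, J. Combin. Theory Ser. A \textbf{119} (2012), 382--396.

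\bibitem{O} OpenAI, \textit{A classification of finite Euclidean Ramsey configurations}, preprint, September 2026, \url{https://github.com/openai/math}.

\end{thebibliography}
\end{document}
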